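\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ques}{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\newtheorem*{thmE}{Theorem E}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\A}{\mathcal A}
\newcommand{\Pol}{\mathcal P}
\newcommand{\Ob}{\overline{\mathcal O}}
\newcommand{\RP}{\mathbf{RP}^{[\infty]}}
\newcommand{\ulim}[1]{#1\text{-}\!\lim_{(m,n)}}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title[Polynomial IP$^*$-recurrence]{Polynomial IP$^*$-recurrence, pro-nilsystems and combinatorial consequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A point of a topological dynamical system is distal exactly when its return times meet every IP set. We determine the points whose return times meet every polynomial IP set: they are the almost automorphic points of infinite order. In particular, a minimal system is polynomially IP$^*$-recurrent if and only if it is an inverse limit of nilsystems. The proof constructs minimal idempotents of $\beta\Z^2$ with prescribed polynomial limits, using the $\Z^2$-system that Huang, Shao and Ye attach to a family of polynomials.

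It follows that every polynomial IP$^*$ set is piecewise Nil-Bohr$_0$, which is false for IP$^*$ sets. It also follows that the set of parameters of a polynomial pattern in a central set is central, while the analogous statements for IP$^*$ and central$^*$ sets fail.
\end{abstract}

\maketitle

\section{Introduction}

We write $\Pol$ for the set of polynomials $p$ with $p(\Z)\subseteq\Z$ and $p(0)=0$, and we call $p$ \emph{nonlinear} if $\deg p\ge2$. For $S\subseteq\Z$ and a finite non-empty $\A\subseteq\Pol$ put
\[
S_\A=\{(m,n)\in\Z^2:\ m+p(n)\in S\text{ for all }p\in\A\},\qquad S_p=S_{\{p\}}.
\]

\subsection{Combinatorial motivation}

Let $\alpha$ range over the finite non-empty subsets of $\N$. An \emph{IP set} in $\Z$ or $\Z^2$ is the set of all sums $g_\alpha=\sum_{k\in\alpha}g_k$ of a sequence $(g_k)$. A \emph{polynomial IP set}, or \emph{VIP set} \cite{BFM}, is the set of values of a map
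\[
\alpha\longmapsto\sum_{\gamma\subseteq\alpha,\ 1\le|\gamma|\le k}c_\gamma ,
\]
where $k\in\N$ and $c_\gamma\in\Z$. The basic example is $\{m_\alpha+p(n_\alpha)\}$ with $p\in\Pol$. A set is \emph{central} if it belongs to a minimal idempotent ultrafilter. A set is IP$^*$, VIP$^*$ or central$^*$ if it meets every set of the corresponding class. Thus for $C\subseteq\Z$ and $p\in\Pol$,
\begin{equation}\label{eq:chain}
C\text{ is VIP}^*\ \Longrightarrow\ C_p\text{ is IP}^*\ \Longrightarrow\ C_p\text{ is central}^*.
\end{equation}
These notions arise naturally in polynomial recurrence. For example, by \cite{BM}, every set $C$ of return times in the polynomial Szemer\'edi theorem for commuting transformations has $C_p$ IP$^*$ for all $p\in\Pol$.

A \emph{Nil-Bohr$_0$ set} is a set containing the return times of a point of a nilsystem to one of its neighbourhoods. A set is \emph{piecewise Nil-Bohr$_0$} if it contains the intersection of a Nil-Bohr$_0$ set with a \emph{thick} set, that is, a set containing arbitrarily long intervals. Extending work of Bergelson, Furstenberg and Weiss \cite{BFW}, Host and Kra \cite{HK} proved that a set meeting every set of sums with gaps less than $d$ is piecewise Nil-Bohr$_0$ of step $d$. Cao and Zhao \cite{CZ} recently showed that Nil-Bohr$_0$ sets of step $d$ do meet all such sets. For IP$^*$ sets there is no structure theorem of this kind (see Remark \ref{rem:sharp}).

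\begin{ques}\label{q1}
Is every VIP$^*$ set piecewise Nil-Bohr$_0$?
\end{ques}

Bergelson and Hindman \cite{BH} showed that for linear patterns many notions of largeness pass from a set to the set of parameters of the patterns it contains. They also raised the problem of polynomial patterns \cite[Question 4.7]{BH}. Huang, Shao and Ye \cite{HSY23} solved it for piecewise syndetic sets. If $S$ is central, the polynomial central sets theorem \cite{HM} gives an IP set inside $S_\A$.

\begin{ques}\label{q2}
If $S$ is central, central$^*$ or IP$^*$, must $S_\A$ have the same property?
\end{ques}

\subsection{Dynamical motivation}

A \emph{topological dynamical system} (t.d.s.) $(X,T)$ consists of a compact metric space and a homeomorphism. Put $N(x,U)=\{n\in\Z:T^nx\in U\}$. A point $x$ is \emph{IP$^*$-recurrent} if $N(x,U)$ is IP$^*$ for every neighbourhood $U$ of $x$. \emph{VIP$^*$-recurrence}, also called polynomial IP$^*$-recurrence, is defined in the same way.

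Furstenberg \cite[Theorem 9.11]{F81} proved that the IP$^*$-recurrent points are the distal points. Bergelson and Leibman \cite{BL} characterized nilsystems by recurrence along \emph{finite} IP sets of a bounded size, and showed that finite polynomial IP sets lead to the same class. Higher order almost automorphy is described in \cite{HSY16} by sums with gaps and by finite IP sets.

For infinite sets the linear and polynomial notions differ. Nilsystems are VIP$^*$-recurrent \cite{BL}, while distal systems need not be, by examples of Pavlov \cite{P}. This places the polynomial notion somewhere between nilsystems and distal systems, and leads to the main problem of this paper.

\begin{ques}\label{q3}
Which points, and which minimal systems, are polynomially IP$^*$-recurrent?
\end{ques}

Questions \ref{q1} and \ref{q3} are the gaps left by \cite{HK} and \cite{BL}. We do not claim that they are printed there as numbered problems, and we know of no earlier answer to them.

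\subsection{Main results of the paper}

We answer all three questions.

\begin{thmA}
Let $\A\subseteq\Pol$ be a finite non-empty family of nonlinear polynomials, $S\subseteq\Z$, and $\Theta$ a thick set. Then $(S\cap\Theta)_\A$ is central, or there are a Nil-Bohr$_0$ set $B$ and a thick set $\Theta'\subseteq\Theta$ with $S\cap B\cap\Theta'=\emptyset$. Consequently:
\begin{enumerate}
\item If $C_p$ is central$^*$ for one nonlinear $p\in\Pol$, then $C$ is piecewise Nil-Bohr$_0$. In particular this holds for every VIP$^*$ set $C$.
\item $S$ meets every Nil-Bohr$_0$ set in a syndetic set if and only if $(S\cap\Theta)_\A$ is central for every thick set $\Theta$.
\end{enumerate}
\end{thmA}

\begin{thmB}
Let $\A\subseteq\Pol$ be finite and non-empty.
\begin{enumerate}
\item If $S$ is central in $\Z$, then $S_\A$ is central in $\Z^2$.
\item If $\A$ contains a nonlinear polynomial, there is an IP$^*$ set $C$ such that $C_\A$ is not central$^*$.
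\end{enumerate}
\end{thmB}

Every piecewise syndetic set has a central translate, so Theorem B(1) contains \cite[Theorem A]{HSY23}.

For a minimal system let $\pi:X\to X_\infty$ be the map onto its maximal $\infty$-step pro-nilfactor, and let $\RP=\{(x,y):\pi(x)=\pi(y)\}$. A point $x$ is \emph{$\infty$-step almost automorphic} if its orbit closure is minimal and, in that orbit closure, $\pi^{-1}(\pi(x))=\{x\}$.

\begin{thmC}
Let $(X,T)$ be a t.d.s., $x\in X$, and $p\in\Pol$ nonlinear. The following are equivalent:
\begin{enumerate}
\item $x$ is $\infty$-step almost automorphic;
\item $x$ is VIP$^*$-recurrent;
\item $N(x,U)_p$ is IP$^*$ for every neighbourhood $U$ of $x$;
\item $N(x,U)_p$ is central$^*$ for every neighbourhood $U$ of $x$.
\end{enumerate}
\end{thmC}

\begin{thmD}
Let $(X,T)$ be minimal and $p\in\Pol$ nonlinear.
\begin{enumerate}
\item For $x,y\in X$ the following are equivalent:
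\begin{itemize}
\item $(x,y)\in\RP$;
\item $N(x,V)_p$ is central for every neighbourhood $V$ of $y$;
\item $N(x,V)$ contains a VIP set for every neighbourhood $V$ of $y$.
\end{itemize}
\item The following are equivalent:
\begin{enumerate}
\item $(X,T)$ is an inverse limit of nilsystems;
\item every point is VIP$^*$-recurrent;
\item for every $x$ and every neighbourhood $U$ of $x$, both $N(x,U)$ and $\{n:T^{p(n)}x\in U\}$ are IP$^*$.
\end{enumerate}
\end{enumerate}
\end{thmD}

These results rest on the next one. If $u$ is a minimal idempotent of $\beta\Z$, then the limit of $T^nx$ along $u$ is proximal to $x$. Once a nonlinear term is added, the limit can be any point of the nil-fibre.

\begin{thmE}
Let $(X,T)$ be a t.d.s., $x\in X$, and let $x'$ be a minimal point proximal to $x$. Let $Z$ be the orbit closure of $x'$ and $\pi:Z\to Z_\infty$ the factor map. Let $p_1,\dots,p_d\in\Pol$ be distinct. Let $(y_1,\dots,y_d)\in Z^d$ be a minimal point of $T\times\cdots\times T$ such that
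\[
\pi(y_i)=\pi(x')\ \text{ for all }i,\qquad y_i=x'\ \text{ whenever }p_i\text{ is not nonlinear}.
\]
Then there is a minimal idempotent $u\in\beta\Z^2$ with
\[
\ulim{u}T^{m+p_i(n)}x=y_i,\qquad 1\le i\le d.
\]
\end{thmE}

\subsection{The main ideas of the proofs}

The key idea is due to Huang, Shao and Ye \cite{HSY23}. The whole polynomial orbit $(T^{p(j)}x)_{j\in\Z}$ is regarded as one point $\xi_x$ of a $\Z^2$-system, on which one generator applies $T$ to all coordinates and the other shifts the index $j$. For nonlinear $p$ the polynomials $p(n+j)$ are essentially distinct, so a saturation theorem makes the coordinates independent over the pro-nilfactor. They then obtain a dense set of minimal points by modifying a given one periodically, with automorphisms of the universal minimal flow. Lemmas \ref{lem:sat} and \ref{lem:seed} below are versions of these steps.

Density of minimal points is not enough for Theorem E. We need a minimal point with prescribed coordinates which is also \emph{proximal} to $\xi_x$. Given a minimal point $\eta$ with the right coordinates, we find a partner $\zeta$ in its orbit closure which is proximal to $\xi_x$ and for which the pair $(\eta,\zeta)$ is minimal. We copy a distant block of $\zeta$ into $\eta$, periodically. The result is still minimal, and it is close to $\xi_x$ on that block. We repeat this infinitely often, aligning the blocks as in the classical constructions of minimal subshifts so that the limit remains minimal.

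\subsection{Organization of the paper}

Section \ref{s:pre} lists the known results that we use. Section \ref{s:ind} studies the induced system, and Section \ref{s:E} proves Theorem E. Theorems C and D are proved in Section \ref{s:CD}, and Theorems A and B in Section \ref{s:AB}. Section \ref{s:q} contains some questions.

\section{Preliminaries}\label{s:pre}

\subsection{Group actions}

Let $G$ be $\Z$ or a finite index subgroup of $\Z^2$, acting on a compact Hausdorff space. We write $\Ob(z)$ for the orbit closure of $z$. The point $z$ is \emph{minimal} if $\Ob(z)$ is minimal. Equivalently, it returns to each of its neighbourhoods along a syndetic set. For $P\in\N$ put $H_P=\Z\times P\Z$. The following facts are standard \cite{Au,GH}.

\begin{lem}\label{lem:basic}
\begin{enumerate}
\item A point is minimal for $G$ if and only if it is minimal for a given finite index subgroup of $G$.
\item A factor map between minimal systems is semi-open, that is, the image of a non-empty open set has non-empty interior.
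\end{enumerate}
\end{lem}

\begin{thm}[Glasner {\cite[Theorem 5.1]{G94}}]\label{thm:glasner}
Let $(Z,T)$ be minimal, $z\in Z$ and $a_1,\dots,a_s\in\Z$. Then $(z,\dots,z)$ is a minimal point for the $\Z^2$-action $T^{m+a_1n}\times\cdots\times T^{m+a_sn}$.
\end{thm}

Glasner treats $a_i=i$. The general case follows by replacing $m$ with $m+An$ for a large $A$ and projecting to some of the coordinates.

\subsection{Ultrafilters}

The semigroup $\beta G$, written multiplicatively, acts on every $G$-system by $qz=q\text{-}\lim_g gz$. The map $q\mapsto qz$ is continuous with image $\Ob(z)$, and $(qr)z=q(rz)$. This action commutes with continuous equivariant maps. We regard $\beta\Z$ as a subsemigroup of each $\beta H_P$ through $m\mapsto(m,0)$. We use the following facts \cite{Au,HS}.

\begin{enumerate}
\item[(U1)] Every left ideal contains a minimal left ideal $L$. Such an $L$ is closed and contains idempotents, which are called \emph{minimal}. For every $q$, $Lq$ is a minimal left ideal. If $v\in L$ is idempotent, then $vL$ is a group with identity $v$.
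\item[(U2)] If $u$ is a minimal idempotent and $L$ is a minimal left ideal, there is an idempotent $w\in L$ with $uw=w$ and $wu=u$.
\item[(U3)] If $q$ lies in a minimal left ideal, then $qz$ is minimal. Every minimal point is fixed by some minimal idempotent.
\item[(U4)] If $u$ is idempotent, then $z$ and $uz$ are proximal. If $z'$ is minimal and proximal to $z$, there is a minimal idempotent $u$ with $uz=uz'=z'$.
\item[(U5)] Every member of an idempotent contains an IP set. Minimal idempotents of $\beta H_P$ are minimal idempotents of $\beta\Z^2$.
\end{enumerate}

\subsection{Pro-nilfactors}

A \emph{nilsystem} is a translation on a compact quotient of a nilpotent Lie group by a discrete subgroup. Every minimal system has a largest factor $X_\infty$ that is an inverse limit of nilsystems \cite{DDMSY,SY}. This factor is distal and uniquely ergodic. If $z\in X_\infty$ and $W$ is a neighbourhood of $z$, then $N(z,W)$ is a Nil-Bohr$_0$ set.

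\begin{thm}[Bergelson--Leibman \cite{BL}]\label{thm:BL}
Every Nil-Bohr$_0$ set is VIP$^*$.
\end{thm}

Together with (U5), this gives
\begin{equation}\label{eq:nil}
\ulim{u}T^{m+p(n)}z=z
\end{equation}
for every $z\in X_\infty$, every $p\in\Pol$ and every idempotent $u\in\beta\Z^2$. In particular, idempotents of $\beta\Z$ fix every point of $X_\infty$.

The next result is the polynomial saturation theorem of Qiu \cite[Theorem B]{Q}, which builds on \cite{GHSWY}. We quote it in the form of \cite[Theorem 1.1]{GKLMRR}. Polynomials are \emph{essentially distinct} if no difference of two of them is constant.

\begin{thm}\label{thm:sat}
Let $(X,T)$ be minimal, $U_1,\dots,U_k\subseteq X$ non-empty open sets, and $q_1,\dots,q_k\in\Z[n]$ essentially distinct. If $\bigcap_iT^{-q_i(n)}\inte\pi(U_i)\ne\emptyset$ for some $n\in\Z$, then $\bigcap_iT^{-q_i(n)}U_i\ne\emptyset$ for some $n\in\Z$.
\end{thm}

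\section{The induced system and its admissible points}\label{s:ind}

In this section and the next we keep the notation and hypotheses of Theorem E. Let $I_2$ be the set of $i$ for which $p_i$ is nonlinear and $I_1$ its complement. Write $p_i(n)=a_in$ for $i\in I_1$.

\subsection{A normalization}

The set of \emph{coordinates} is $I_1\sqcup(\Z\times I_2)$. To a coordinate $c$ we attach the polynomial
\[
q_c(n)=p_i(n)\ \text{ if }c=i\in I_1,\qquad q_c(n)=p_i(n+j)\ \text{ if }c=(j,i).
\]

\begin{lem}\label{lem:norm}
In proving Theorem E we may assume that the $q_c$ have integer coefficients and are essentially distinct.
\end{lem}

\begin{proof}
For $i,i'\in I_2$ there is at most one $h\in\Z$ such that $p_i(n+h)-p_{i'}(n)$ is constant, because $p_i$ has degree at least $2$. If $i=i'$ this is $h=0$. If $i\ne i'$ it is not $0$, since $p_i-p_{i'}$ is a non-zero polynomial vanishing at $0$.

Let $D$ be a common multiple of the denominators of all coefficients, larger than all these $|h|$. The family $p_i(Dn)$ has the required properties. A minimal idempotent for this family is carried by $(m,n)\mapsto(m,Dn)$ to a minimal idempotent of $\beta H_D$ that works for the original family. It is minimal in $\beta\Z^2$ by (U5).
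\end{proof}

We make this assumption from now on. It is a variant of condition $(\spadesuit)$ in \cite{HSY23}.

\subsection{The induced system}

Following \cite{HSY23}, let $\Omega(X)=X^{I_1}\times X^{\Z\times I_2}$, with the $\Z^2$-action
\begin{equation}\label{eq:action}
((m,n)\theta)_i=T^{m+a_in}\theta_i,\qquad((m,n)\theta)_{j,i}=T^m\theta_{j+n,i}.
\end{equation}
We call $(\theta_i)_{i\in I_1}$ the \emph{linear part} of $\theta$, and $(\theta_{j,i})_{i\in I_2}$ its \emph{$j$-th row}. For $z\in X$ define $\xi_z\in\Omega(X)$ by $(\xi_z)_c=T^{q_c(0)}z$. Then
\[
((m,n)\xi_z)_c=T^{m+q_c(n)}z .
\]
By (U4), Theorem E will follow once we find a minimal point that is proximal to $\xi_x$, has linear part $(y_i)_{i\in I_1}$, and has $0$-th row $(y_i)_{i\in I_2}$.

Let $\Lambda:\Omega(Z)\to Z^{I_1}\times Z_\infty^{\Z\times I_2}$ be the equivariant map that keeps the linear part and applies $\pi$ to all other coordinates. We call $\theta\in\Omega(Z)$ \emph{admissible} if $\Lambda\theta=\Lambda\xi_{x'}$, that is, if
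\[
\theta_i=x'\quad(i\in I_1),\qquad\pi(\theta_{j,i})=T^{p_i(j)}\pi(x')\quad(j\in\Z,\ i\in I_2).
\]

\subsection{Three lemmas}

\begin{lem}\label{lem:sat}
If $\eta$ is admissible and minimal, then $\eta\in\overline{H_P\,\xi_{x'}}$ for every $P\in\N$.
\end{lem}

\begin{proof}
Let $O=\{\theta:\theta_c\in U_c\text{ for }c\in F\}$ be a neighbourhood of $\eta$ in $\Omega(Z)$, where $F$ is finite and the $U_c$ are open. Put $W_c=\inte\pi(U_c)$. By semi-openness, $U_c\cap\pi^{-1}W_c$ is dense in $U_c$. Hence the closed set
\[
D_c=\overline{U_c}\setminus(U_c\cap\pi^{-1}W_c)
\]
is nowhere dense in $Z$.

The set $Y=\overline{H_P\eta}$ is $H_P$-minimal by Lemma \ref{lem:basic}. It contains a minimal set for the subgroup $\Z\times\{0\}$. The $H_P$-translates of that set are again minimal for this subgroup, and their union is dense in $Y$. So one of them, say $Y_0$, meets $O$.

Each coordinate map $Y_0\to Z$ is a factor map of minimal $\Z$-systems. Hence the preimage of $D_c$ under the $c$-th coordinate map is closed and nowhere dense in $Y_0$. Therefore some $\theta\in Y_0\cap O$ has $\theta_c\notin D_c$ for all $c\in F$, and then $\pi(\theta_c)\in W_c$ for all $c\in F$.

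This last condition is open, so it holds for some point $(m,Pn)\eta$. As $\eta$ is admissible, we get
\[
T^{m+q_c(Pn)}\pi(x')\in W_c\qquad(c\in F).
\]
By Theorem \ref{thm:sat} applied to the polynomials $q_c(Pn)$, there is $n'$ for which the open set $\bigcap_{c\in F}T^{-q_c(Pn')}U_c$ is non-empty. It contains some $T^{m'}x'$, because $Z$ is minimal. Thus $(m',Pn')\xi_{x'}\in O$.
\end{proof}

\begin{lem}\label{lem:seed}
There is an admissible minimal point whose $0$-th row is $(y_i)_{i\in I_2}$.
\end{lem}

\begin{proof}
By (U3) there is a minimal idempotent $v\in\beta\Z$ with $vy_i=y_i$ for all $i$. In particular $vx'=x'$ if $I_1\ne\emptyset$. Let $L=\beta\Z\,v$, regarded as a $\Z$-system under translation, which we also denote by $T$. Let $\Z^2$ act on
\[
\widehat\Omega=Z^{I_1}\times L^{\Z\times I_2}
\]
by \eqref{eq:action}. Define $\hat\xi\in\widehat\Omega$ by $\hat\xi_i=x'$ and $\hat\xi_{j,i}=T^{p_i(j)}v$.

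By Theorem \ref{thm:glasner} and (U3), some minimal idempotent $u_0\in\beta\Z^2$ fixes the linear part of $\hat\xi$. The point $\hat\eta=vu_0\hat\xi$ is minimal by (U3). Its linear part is $(x',\dots,x')$, and its other coordinates $r_{j,i}$ lie in the group $vL$.

Let $z\in Z_\infty$. Applying \eqref{eq:nil} to the polynomial $p_i(n+j)-p_i(j)$, and to $v$, we obtain
\[
r_{j,i}z=v\Big(\ulim{u_0}T^{m+p_i(n+j)}vz\Big)=T^{p_i(j)}z .
\]
So $r_{0,i}$ acts trivially on $Z_\infty$, and so does its inverse in $vL$. Put $z_i=r_{0,i}^{-1}y_i\in Z$. Then $\pi(z_i)=\pi(y_i)=\pi(x')$.

Consider the map $\widehat\Omega\to\Omega(Z)$ that keeps the linear part and acts on the coordinate $(j,i)$ by $r\mapsto rz_i$. It is continuous and equivariant, so the image $\eta$ of $\hat\eta$ is minimal. Finally,
\[
\eta_{0,i}=vy_i=y_i,\qquad\pi(\eta_{j,i})=r_{j,i}\pi(z_i)=T^{p_i(j)}\pi(x').\qedhere
\]
\end{proof}

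\begin{lem}\label{lem:partner}
Let $\eta$ be admissible and minimal, and let $P\in\N$. There is an admissible point $\zeta\in\overline{H_P\eta}$ such that $\zeta$ is proximal to $\xi_x$ and $(\eta,\zeta)$ is a minimal point of $\Omega(Z)\times\Omega(Z)$.
\end{lem}

\begin{proof}
Write $H=H_P$. We choose three elements of $\beta H$:
\begin{itemize}
\item by (U4), an element $e\in\beta\Z$ with $ex=ex'=x'$, so that $e\xi_x=e\xi_{x'}=\xi_{x'}$;
\item by Lemma \ref{lem:sat}, an element $r$ with $r\xi_{x'}=\eta$;
\item by Lemma \ref{lem:basic} and (U3), a minimal idempotent $u$ with $u\eta=\eta$.
\end{itemize}
By (U1), $\beta H\,ure$ is a minimal left ideal. By (U2) it contains an idempotent $w=sure$, with $s\in\beta H$, such that $uw=w$ and $wu=u$.

Put $\zeta=w\xi_x$. It is proximal to $\xi_x$ by (U4), and
\[
\zeta=w\xi_{x'}=s\eta\in\overline{H\eta}.
\]
We have $u\zeta=uw\xi_x=\zeta$ and $u\eta=\eta$. So $(\eta,\zeta)$ is minimal for $H$, hence for $\Z^2$.

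It remains to check that $\zeta$ is admissible. Let $b=\Lambda\xi_{x'}=\Lambda\eta$. Then $ub=\Lambda(u\eta)=b$, and therefore
\[
\Lambda\zeta=wb=wub=ub=b.\qedhere
\]
\end{proof}

\section{The proof of Theorem E}\label{s:E}

For $\theta,\theta'\in\Omega(X)$, write $\theta\sim_k\theta'$ if they are within distance $1/k$ in every coordinate of the linear part and of the rows $|j|\le k$. This is a closed condition, and the sets $\{\theta:\theta\sim_k\theta'\}$ form a neighbourhood base at $\theta'$. A \emph{$P$-block} is an interval $[tP,(t+1)P)$ of rows, where $t\in\Z$.

We construct admissible minimal points $\eta^k$, integers $R_k\ge k$ and $P_k$, closed sets $Y_k$, and elements $g_k\in\Z^2$. Let $\eta^1$ be given by Lemma \ref{lem:seed}, and put $R_1=P_0=1$. Suppose that $\eta^k$ and $R_k$ have been constructed, with $\eta^k\in Y_l$ for all $l<k$.

\medskip
\noindent{\bf Step 1}: Recording the recurrence of $\eta^k$.

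By minimality and compactness, there is a finite set $F_k\subseteq\Z^2$ such that every $\theta\in\Ob(\eta^k)$ satisfies $f\theta\sim_k\eta^k$ for some $f\in F_k$. This property is unchanged if we translate $F_k$. So we may choose $F_k$, and a multiple $P_k$ of $P_{k-1}$, such that
\[
k\le n<P_k-k\qquad\text{for all }(m,n)\in F_k .
\]
Define
\[
Y_k=\{\theta\in\Omega(Z):\text{ for each }h\in H_{P_k}\text{ there is }f\in F_k\text{ with }(f+h)\theta\sim_k\eta^k\}.
\]
This set is closed, is $H_{P_k}$-invariant, and contains $\eta^k$. For $h=(m,tP_k)$, the condition on $\theta$ involves only its linear part and its rows in the block $[tP_k,(t+1)P_k)$. Hence:
\begin{itemize}
\item[$(*)$] Let $\theta,\theta'\in Y_k$ have the same linear part. Let $\theta''$ have this linear part too, and agree on each $P_k$-block with $\theta$ or with $\theta'$. Then $\theta''\in Y_k$.
\end{itemize}

\medskip
\noindent{\bf Step 2}: The construction of $\eta^{k+1}$.

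Apply Lemma \ref{lem:partner} to $\eta^k$ and $P_k$, and let $\zeta$ be the resulting point. For $l\le k$ we have $H_{P_k}\subseteq H_{P_l}$, so $\zeta\in\overline{H_{P_k}\eta^k}\subseteq Y_l$.

Since $\zeta$ and $\xi_x$ are proximal, the set $\{g:g\zeta\sim_kg\xi_x\}$ contains a translate of every finite subset of $\Z^2$. Choose $g_k=(m_k,n_k)$ in this set with $|n_k|>R_k+k+P_k$.

Let $J$ be the union of the $P_k$-blocks that meet $[n_k-k,n_k+k]$. It is disjoint from $[-R_k,R_k]$. Choose a multiple $Q$ of $P_k$ so large that $J+Q\Z$ is also disjoint from $[-R_k,R_k]$.

For $\theta,\theta'\in\Omega(Z)$, let $\Phi(\theta,\theta')$ be obtained from $\theta$ by replacing its rows in $J+Q\Z$ with those of $\theta'$. Put
\[
\eta^{k+1}=\Phi(\eta^k,\zeta),\qquad R_{k+1}=|n_k|+k .
\]
The map $\Phi$ is continuous and commutes with $H_Q$, and the pair $(\eta^k,\zeta)$ is minimal. By Lemma \ref{lem:basic}, applied twice, $\eta^{k+1}$ is minimal. It is admissible because $\eta^k$ and $\zeta$ are. Moreover:
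\begin{enumerate}
\item[(a)] $\eta^{k+1}$ agrees with $\eta^k$ on the rows $|j|\le R_k$;
\item[(b)] $\eta^{k+1}\in Y_l$ for all $l\le k$;
\item[(c)] $g_k\eta^{k+1}\sim_kg_k\xi_x$.
\end{enumerate}
Here (b) follows from $(*)$, since $J+Q\Z$ is a union of $P_l$-blocks. Statement (c) holds because $\eta^{k+1}$ has the same linear part as $\zeta$ and the same rows in $[n_k-k,n_k+k]$. Since $R_{k+1}>R_k$, the induction can continue.

\medskip
\noindent{\bf Step 3}: Passing to the limit.

By (a), the points $\eta^k$ converge to an admissible point $\eta$ that agrees with $\eta^k$ on the rows $|j|\le R_k$. In particular, the $0$-th row of $\eta$ is $(y_i)_{i\in I_2}$. Its linear part is $(x',\dots,x')=(y_i)_{i\in I_1}$.

By (b), $\eta\in Y_k$ for every $k$. As $R_k\ge k$, the relation $\theta\sim_k\eta^k$ is equivalent to $\theta\sim_k\eta$. So the set $\{g:g\eta\sim_k\eta\}$ meets $F_k+h$ for every $h\in H_{P_k}$, and is therefore syndetic. Hence $\eta$ is minimal.

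The rows involved in (c) lie in $[-R_{k+1},R_{k+1}]$, so $g_k\eta\sim_kg_k\xi_x$ for every $k$. Hence $\eta$ is proximal to $\xi_x$.

By (U4) there is a minimal idempotent $u\in\beta\Z^2$ with $u\xi_x=\eta$. Reading off the linear part and the $0$-th row gives $\ulim{u}T^{m+p_i(n)}x=y_i$ for every $i$. This proves Theorem E.\qed

\section{The proofs of Theorems C and D}\label{s:CD}

\subsection{The proof of Theorem C}

Assume (1), and let $U$ be a neighbourhood of $x$. We work in $\Ob(x)$. The fibre of $\pi$ through $x$ is $\{x\}$, so by compactness there is a neighbourhood $W$ of $\pi(x)$ with $\pi^{-1}W\subseteq U$. Thus $N(x,U)$ is a Nil-Bohr$_0$ set, and Theorem \ref{thm:BL} gives (2). The implications (2)$\Rightarrow$(3)$\Rightarrow$(4) are \eqref{eq:chain}.

Assume (4). A central$^*$ set belongs to every minimal idempotent, so
\[
\ulim{u}T^{m+p(n)}x=x
\]
for every minimal idempotent $u\in\beta\Z^2$. Take a minimal idempotent $e\in\beta\Z$ and put $x'=ex$. This point is minimal and proximal to $x$.

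Let $y\in\Ob(x')$ satisfy $\pi(y)=\pi(x')$. Theorem E with $d=1$ gives a minimal idempotent along which the limit above equals $y$. Hence $y=x$. So the fibre of $\pi$ through $x'$ is $\{x\}$. In particular $x=x'$, and (1) holds.\qed

\subsection{The proof of Theorem D}

(1) Suppose that $\pi(x)=\pi(y)$. Theorem E with $x'=x$ shows that $N(x,V)_p$ is central for every neighbourhood $V$ of $y$. A central set contains an IP set $\{(m_\alpha,n_\alpha)\}$, so $N(x,V)$ then contains the VIP set $\{m_\alpha+p(n_\alpha)\}$.

Suppose instead that $\pi(x)\ne\pi(y)$. Choose neighbourhoods $V$ of $y$ and $W$ of $\pi(x)$ with $\pi(V)\cap W=\emptyset$. Then $N(x,V)$ misses the V IP$^*$ set $N(\pi(x),W)$, so it contains no VIP set.

(2) Theorem C gives (a)$\Leftrightarrow$(b). The sets $\{n_\alpha\}$ and $\{p(n_\alpha)\}$ are VIP sets, so (b)$\Rightarrow$(c).

Assume (c). By Furstenberg's theorem \cite[Theorem 9.11]{F81}, $X$ is distal. Suppose that $\pi(x_0)=\pi(y_0)$ with $x_0\ne y_0$. The orbit closure of $(x_0,y_0)$ projects onto $X$, misses the diagonal, and lies in $\RP$. So all fibres of $\pi$ have diameter at least some $\delta>0$.

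Let $U$ be a non-empty open set whose closure has diameter less than $\delta$, and put $U'=X\setminus\overline U$. Then $\pi(U')=X_\infty$. For $J\in\N$ consider the open set
\[
G_J=\bigcup_{n\in\Z}\ \bigcap_{j=0}^JT^{-p(n+j)}U' .
\]
Let $D$ be a common denominator of the coefficients of $p$, and let $U_0$ be any non-empty open set. Apply Theorem \ref{thm:sat} to the sets $U_0,U',\dots,U'$ and the polynomials $0,p(Dn),\dots,p(Dn+J)$. It shows that $G_J$ meets $U_0$, so $G_J$ is dense.

By Baire's theorem there is $x\in U\cap\bigcap_JG_J$. Then $\{n:T^{p(n)}x\in U\}$ misses a thick set. Every thick set contains an IP set, so this contradicts (c). Hence $\pi$ is injective, which is (a).\qed

\section{Combinatorial consequences}\label{s:AB}

On sequence spaces, $T$ denotes the left shift.

\subsection{The proof of Theorem A}

Let $x=(1_S,1_\Theta)\in\{0,1\}^\Z\times\{0,1\}^\Z$ and $X=\Ob(x)$. Let $V_1$ and $V_2$ be the clopen subsets of $X$ on which the first, respectively the second, sequence has the symbol $1$ at the origin. Put $V=V_1\cap V_2$, so that $N(x,V)=S\cap\Theta$.

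Since $\Theta$ is thick, the set of $q\in\beta\Z$ for which $q1_\Theta$ is the constant sequence $1$ is a non-empty left ideal. Let $e$ be a minimal idempotent in it. Put $x'=ex$, $Z=\Ob(x')$ and $z=\pi(x')\in Z_\infty$. Then $Z\subseteq V_2$. There are two cases.

\medskip
\noindent{\bf Case 1}: $z=\pi(y)$ for some $y\in V\cap Z$.

Apply Theorem E with $y_i=y$ for all $i$. This is allowed because every member of $\A$ is nonlinear. As $V$ is open, $(S\cap\Theta)_\A$ belongs to the resulting minimal idempotent, so it is central.

\medskip
\noindent{\bf Case 2}: $z\notin\pi(V\cap Z)$.

Choose a neighbourhood $W$ of $z$ whose closure misses the compact set $\pi(V\cap Z)$, and put $B=N(z,W)$. The whole orbit of $(x',z)$ lies in the open set
\[
G=(V_2\times Z_\infty)\setminus(V\times\overline W).
\]
Moreover $(x',z)=e(x,z)$ belongs to the orbit closure of $(x,z)$. Hence $\Theta'=N((x,z),G)$ is thick, and it is contained in $\Theta$. If $n\in\Theta'\cap B$, then $T^nx\in V_2\setminus V$, so $n\notin S$. This proves the dichotomy.

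\medskip
For (1), take $S=\Z\setminus C$ and $\Theta=\Z$. The set $S_p$ misses $C_p$, so it is not central. Therefore $B\cap\Theta'\subseteq C$ for some Nil-Bohr$_0$ set $B$ and some thick set $\Theta'$. The last assertion of (1) follows from \eqref{eq:chain}.

For (2), suppose first that $S\cap B$ is syndetic for every Nil-Bohr$_0$ set $B$. Then the second alternative never occurs.

Conversely, suppose that $S\cap B$ is not syndetic for some such $B$. Then $\Theta=\Z\setminus(S\cap B)$ is thick, and $S\cap\Theta$ misses $B$. By Theorem \ref{thm:BL}, $S\cap\Theta$ contains no VIP set. So $(S\cap\Theta)_\A$ contains no IP set and is not central.\qed

\subsection{The proof of Theorem B}

(1) Let $e\in\beta\Z$ be a minimal idempotent containing $S$. Put $x=1_S$ and $x'=ex$. Then $x'$ is minimal, is proximal to $x$, and has the symbol $1$ at the origin. Theorem E with $y_i=x'$ for all $i$ gives a minimal idempotent containing $S_\A$.

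(2) Let $(X,T)$ be minimal, distal and not uniquely ergodic, for example Furstenberg's skew product on the $2$-torus \cite{F61}. Then $X\ne X_\infty$, so there are $x\ne y$ with $\pi(x)=\pi(y)$. Take a neighbourhood $V$ of $y$ with $x\notin\overline V$, and put
\[
S=N(x,V),\qquad C=\Z\setminus S .
\]
Since $x$ is distal, $C$ is IP$^*$. Let $p\in\A$ be nonlinear. By Theorem D(1), the set $S_p$ is central, and it is disjoint from $C_\A$. So $C_\A$ is not central$^*$.\qed

\begin{rem}\label{rem:sharp}
The same example shows that nonlinearity is needed in Theorem A. By Theorem D(1), the set $S$ above contains a VIP set, so it meets every Nil-Bohr$_0$ set $N(z,W)$. The intersection is syndetic, because $(x,z)$ is a point of a distal system and is therefore minimal.

It follows that the IP$^*$ set $C$ is not piecewise Nil-Bohr$_0$. Also $S$ contains no IP set, so $S_\A$ is not central if $\A$ contains a polynomial of degree at most $1$.
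\end{rem}

\section{Some open questions}\label{s:q}

Theorem A(2) describes the sets $S$ for which $(S\cap\Theta)_p$ is central for \emph{every} thick set $\Theta$. We do not have an exact criterion for a single set.

\begin{ques}
Let $p\in\Pol$ be nonlinear. For which $S\subseteq\Z$ is $S_p$ central?
\end{ques}

In Theorem D(2)(c), the condition on $N(x,U)$ is used only to obtain distality.

\begin{ques}
Let $(X,T)$ be minimal, and suppose that $\{n:T^{n^2}x\in U\}$ is IP$^*$ for every $x$ and every neighbourhood $U$ of $x$. Must $(X,T)$ be an inverse limit of nilsystems?
\end{ques}

\end{document}
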